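\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\jx}{\langle x\rangle}

\title[Anomalously slow decay without integrability]{Anomalously slow decay without integrability: Talanov waves of general focusing nonlinear Schr\"odinger equations}
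\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Rogue waves of infinite order are finite-mass solutions of the cubic focusing nonlinear Schr\"odinger equation that form no solitons and yet decay only like $t^{-1/3}$. We show that such behavior does not depend on integrability. For every focusing nonlinearity on the line that behaves at small amplitude like a mass-subcritical power $|q|^{2\sigma}q$, we construct solutions of finite energy and variance that decay exactly like $t^{-1/(2+\sigma)}$ and approach an explicit self-similar profile of any prescribed mass. These solutions do not resolve into solitons and radiation. After rescaling, they realize Talanov's collapse in the semiclassical limit for every subcritical power. The construction rests on a solvability estimate for the linearized equation that loses only a power of $t$, despite modulational instability.
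\end{abstract}
\maketitle

\section{Introduction}
The envelope of a wave packet in a self-focusing medium obeys a nonlinear Schr\"odinger (NLS) equation
\begin{equation}
\ii q_t+\tfrac12q_{xx}+f(|q|^2)q=0,\quad q=q(x,t),\quad x\in\mathbb{R}.
\label{nls}
\end{equation}
The choice $f(\rho)=\rho$ is completely integrable, but in applications it is only a first approximation, and other powers also occur. For all of these equations the soliton resolution conjecture predicts that a solution separates for large $t$ into localized waves of constant size and radiation that spreads linearly in time. In the cubic case this is a theorem for generic data with $q,q_x,xq\in L^2(\mathbb{R})$ \cite{BJM18}.

In 1965, V. I. Talanov \cite{Talanov} found that the dispersionless approximation of the cubic equation has solutions with parabolic density that collapse to a point. Suleimanov \cite{Suleimanov} proposed a special solution of the cubic equation as the dispersive regularization of this collapse. The same solution was obtained by Bilman, Ling, and Miller \cite{BLM} as a limit of rogue waves of increasing order. Buckingham, Jenkins, and Miller \cite{BuJM} then confirmed Suleimanov's picture for semiclassical soliton ensembles. Bilman and Miller \cite{BM} analyzed the whole family of these \emph{rogue waves of infinite order} $\Psi$. They proved that $\|\Psi\|_{L^2}^2=8$ and that
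\begin{equation}
t^{\frac23}|\Psi(t^{\frac23}w,t)|^2\to\tfrac19(54^{\frac23}-w^2),\quad t\to\infty,\quad |w|<54^{\frac13}.
\label{BM-law}
\end{equation}
Thus all of the mass ends in a state that is neither soliton nor radiation.

These results come from Riemann-Hilbert representations, and $\Psi$ decays only like $|x|^{-3/4}$ in space. One may therefore ask whether \eqref{BM-law} is a peculiarity of the integrable equation or a general feature of focusing waves. Our purpose is to show that it is a general feature.

\subsection{Definition of the limiting profile}
We assume throughout that
\begin{equation}
f(\rho)=\rho^\sigma f_1(\rho),\quad 0<\sigma<2,\quad f_1\in C^\infty([0,\infty);\mathbb{R}),\quad f_1(0)=1.
\label{f}
\end{equation}
This covers all mass-subcritical powers, as well as the cubic-quintic and saturable nonlinearities. Set
\begin{equation}
\alpha:=\frac{2}{2+\sigma}\in(\tfrac12,1),\qquad
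R(w):=\left[\tfrac12\alpha(1-\alpha)(w_\mathrm{c}^2-w^2)_+\right]^{1/\sigma},
\label{profile}
\end{equation}
where, given $M>0$, the number $w_\mathrm{c}>0$ is fixed by $\int R\dd w=M$. The pair $\rho=t^{-\alpha}R(x/t^\alpha)$, $u=\alpha x/t$ solves the dispersionless system
\begin{equation}
\rho_t+(\rho u)_x=0,\quad u_t+uu_x=(\rho^\sigma)_x
\label{euler}
\end{equation}
where $\rho>0$. For $\sigma=1$ and $M=8$, $R$ is the profile in \eqref{BM-law}. The system \eqref{euler} also arises in mean field games, and its self-similar solutions are studied from that point of view in \cite{CMP,Munoz}.

Our solutions carry some radiation as well. We call an even function $n(v)$, smooth for $v\ne0$, a \emph{radiation density of order $D$} if, for some positive constants $C$ and $C_j$,
\begin{equation}
C^{-1}\le n(v)\,|v|(1+|v|)^{D}\ln^2(\ee+|v|^{-1})\le C,\qquad |v^jn^{(j)}(v)|\le C_jn(v),\quad j\ge1.
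\label{n}
\end{equation}
Such a function is integrable, and its integral can be as small as we please.

\subsection{Asymptotic results}
Let $\Sigma:=\{q\in H^1(\mathbb{R}):xq\in L^2(\mathbb{R})\}$.

\subsubsection{Behavior for $t$ large}
\begin{theorem}[Anomalous decay for general nonlinearities]
\label{t:main}
Assume \eqref{f}. There is a number $D_0(\sigma)$ with the following property. For each $M>0$ and each radiation density $n$ of order $D\ge D_0(\sigma)$, there exist $T>0$ and an even solution $q\in C([T,\infty);\Sigma)$ of \eqref{nls} with $\|q\|_{L^2}^2=M+\int n\dd v$ such that
\begin{equation}
\lim_{t\to\infty}\sup_{w\in\mathbb{R}}\left|t^\alpha|q(t^\alpha w,t)|^2-R(w)\right|=0.
\label{main-core}
\end{equation}
Moreover, as $t\to\infty$, for each $w_0<w_\mathrm{c}$ and each $v\ne0$,
\begin{equation}
\left\|q_x-\ii\alpha t^{-1}xq\right\|_{L^2(|x|\le w_0t^\alpha)}=o(t^{\alpha-1})\quad\text{and}\quad t|q(vt,t)|^2\to n(v).
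\label{main-rest}
\end{equation}
\end{theorem}

In particular, $t^{1/(2+\sigma)}\|q(\cdot,t)\|_{L^\infty}$ has a positive limit. For every nonlinearity of Kerr type ($\sigma=1$), the law \eqref{BM-law} is thus reproduced with the same exponent and the same constants.

\subsubsection{Failure of resolution into solitons and radiation}
\begin{corollary}[Neither solitons nor scattering]
\label{c:resolution}
Let $q$ be as in Theorem~\ref{t:main}. Then $q(\cdot+x_k,t_k)\rightharpoonup0$ in $L^2(\mathbb{R})$ for all sequences $x_k\in\mathbb{R}$ and $t_k\to\infty$. However, for every $\varphi\in L^2(\mathbb{R})$ and every real phase $\Theta(x,t)$,
\[
\liminf_{t\to\infty}\left\|q(x,t)-t^{-\frac12}\ee^{\ii\Theta(x,t)}\varphi(x/t)\right\|_{L^2(\mathbb{R})}^2\ge M.
\]
\end{corollary}
\begin{proof}
The first claim holds because $q$ tends to zero uniformly. On $|x|\le w_\mathrm{c}t^\alpha$ the mass of $q$ tends to $M$, while that of $t^{-1/2}\varphi(x/t)$ tends to zero.
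\end{proof}

Free waves, with or without a long-range phase correction, have the form $t^{-1/2}\ee^{\ii\Theta}\varphi(x/t)$ up to $o(1)$ in $L^2$. A soliton or breather would produce a nonzero weak limit. Hence there is no equation in the class \eqref{f} for which soliton resolution with an error tending to zero in $L^2$ holds for all data in $\Sigma$. This includes the short-range powers $1<\sigma<2$, for which every solution in $\Sigma$ of the defocusing equation scatters in $L^2$ \cite{TY}. For pure powers, scaling makes our solutions arbitrarily small in $H^1$.

For short-range subcritical powers, Masaki \cite{Masaki} found minimal non-scattering solutions that are not standing waves, without determining their long-time behavior. Slowly spreading states are allowed for in the decomposition of Liu and Soffer \cite{LS} and in the weak form of the conjecture proposed in \cite{HJW}. Whether such states of finite mass exist is a question emphasized in \cite{Soffer}.

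\subsubsection{Semiclassical collapse}
\begin{corollary}[Talanov collapse for every subcritical power]
\label{c:collapse}
Let $0<\sigma<2$ and $M,\eta>0$. There is a family of solutions $q^\hbar\in C(\mathbb{R};\Sigma)$ of
$\ii\hbar q_t+\frac12\hbar^2q_{xx}+|q|^{2\sigma}q=0$
such that, as $\hbar\downarrow0$,
\[
|q^\hbar(x,t)|^2\to(1-t)^{-\alpha}R(x/(1-t)^\alpha)
\]
uniformly for $x\in\mathbb{R}$ and $t\le1-\delta$, for each $\delta>0$. At $t=1$ the density $|q^\hbar|^2$ converges weakly to a point mass $M+\eta$, and $\|q^\hbar\|_{L^\infty}$ is a positive constant times $\hbar^{-1/(2-\sigma)}$.
\end{corollary}
\begin{proof}
Take $f(\rho)=\rho^\sigma$ and $\int n\dd v=\eta$ in Theorem~\ref{t:main}. The solution extends to $q\in C(\mathbb{R};\Sigma)$ because the power is subcritical \cite{Cazenave}. Set $q^\hbar(x,t):=\lambda^{\alpha/2}q(\lambda^\alpha x,\lambda(1-t))^*$ with $\hbar=\lambda^{1-2\alpha}$.
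\end{proof}

\begin{remark}
These are existence statements, and we expect the solutions to be very unstable. The initial data are an output of the construction. We do not describe the solutions for $t<T$, and in the cubic case they differ from $\Psi$, which is not in $\Sigma$.
\end{remark}

\subsection{Method of proof}
The main obstacle is modulational instability. Its growth rate is of order $t^{-\sigma\alpha}=t^{2\alpha-2}$, so perturbations are expected to be amplified by factors $\exp(ct^{2\alpha-1})$ in both directions of time. The classical way around this is to use analytic data on a short time interval \cite{Gerard}. We instead avoid solving any initial- or final-value problem for the linearized equation.

In Section~\ref{s:flow} we replace the sharp edge of $R$ by a slowly evaporating one. This gives an exact solution of \eqref{euler} that has no vacuum and expands everywhere, and whose scale-invariant derivatives grow at most like powers of $\ln t$. The hodograph reduction of \eqref{euler} to axisymmetric potential theory that we use is classical; see \cite{TZ}.

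In Section~\ref{s:parametrix} we correct the particle paths to account for dispersion, allowing for an undetermined smooth force $g$. In Section~\ref{s:error} we remove the remaining error. Expansion lowers the wavenumber of a perturbation in proportion to $\rho$, whereas the band of unstable wavenumbers shrinks in proportion to $\rho^{\sigma/2}$. Because $\sigma<2$, modes cross the edge of the band in one direction only. This yields a positive multiplier identity. By duality, the linearized equation is then solvable with polynomial loss, up to a low-frequency defect, and a fixed-point argument chooses $g$ to cancel the defect. Multiplier and duality arguments of this kind go back to Friedrichs \cite{Friedrichs} and H\"ormander \cite[Chapter 26]{Hormander}.

\subsection{Notation}
We write $s:=\ln t$ and work on $t\ge T$ with $T$ large. Implied constants do not depend on $T$, and in estimates $o(1)$ denotes a quantity tending to zero uniformly as $T\to\infty$. Besides $\lesssim$ and its two-sided version $\sim$, we write
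\[
a\preceq b\quad\text{if $a\le Cs^Cb$ for some $C$},\qquad a\approx b\quad\text{if $a\preceq b$ and $b\preceq a$}.
\]
A smooth function of $(s,z)$ is a \emph{symbol} if it and each of its derivatives is $\preceq1$ in modulus. A positive function $\vt$, even in $z$, is a \emph{weight} if $\partial_s\ln\vt$ and $\partial_z\ln\vt$ are symbols. Sums, products, and real powers of weights are weights. Finally, $\chi$ is a smooth nondecreasing function equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$.

\section{An expanding dispersionless flow}
\label{s:flow}
In this section we construct a solution of \eqref{euler} whose limiting distribution of velocities is $\fn:=M\delta_0+n(v)\dd v$. Let $2m_*$ be the total mass of $\fn$. We label particles by $z\in\mathbb{R}$, which is related to the mass coordinate $m\in(-m_*,m_*)$ by
\[
\dd m=\beta\dd z,\quad\beta:=c\,\omega^{-D},\quad\omega:=\cosh z,\quad\int_\mathbb{R}\beta\dd z=2m_*.
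\]

\begin{proposition}[The base flow]
\label{p:flow}
There is a smooth solution $(\rho_0,u_0)$ of \eqref{euler} on $x\in\mathbb{R}$, $t\ge T$, whose particle paths $X_0(s,z)$ are odd in $z$ and have the following properties.
\begin{enumerate}
\item[(i)] The function $\ell:=\partial_zX_0=\beta/\rho_0$ is a weight, and
\[
\ell\approx t^\alpha+|X_0|,\quad t^\alpha\omega\preceq\ell\preceq t\omega,\quad|\partial_sX_0|\approx|X_0|,\quad\omega\approx1+|X_0|/t.
\]
\item[(ii)] The expansion rate $\fe:=\partial_s\ln\ell=t\,\partial_xu_0$ satisfies $\fe\approx1$ and $|\fe-1|\preceq t^\alpha/\ell$.
\item[(iii)] As $t\to\infty$, $t^\alpha\rho_0(t^\alpha w,t)\to R(w)$ uniformly on $\mathbb{R}$. Also $t^{1-\alpha}u_0(t^\alpha w,t)\to\alpha w$ locally uniformly for $|w|<w_\mathrm{c}$, and $t\rho_0(vt,t)\to n(v)$ locally uniformly for $v\neq0$.
\end{enumerate}
\end{proposition}

\subsection{The hodograph solution}
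With $J:=1/\rho$, the system \eqref{euler} in the coordinates $(t,m)$ is
\begin{equation}
J_t=u_m,\quad u_t=-\gamma^2J_m,\quad\gamma:=\sqrt\sigma J^{-1-\sigma/2}.
\label{p-system}
\end{equation}
Put $y:=2\sigma^{-1/2}J^{-\sigma/2}$, $r:=(u^2+y^2)^{1/2}$, and $2\nu:=1+2/\sigma=1/(1-\alpha)>2$. Then $\partial_J=-\gamma\partial_y$ and $\gamma=\sigma y/(2J)$, and $J$ is a multiple of $y^{1-2\nu}$. Let $P_y(u)$ be the multiple of $y^{2\nu-1}r^{-2\nu}$ with unit integral in $u$, and define
\begin{equation}
\tau(u,y):=J\,(P_y*\fn)(u)=c_\sigma\int\frac{\dd\fn(v)}{((u-v)^2+y^2)^\nu},\quad y>0.
\label{tau}
\end{equation}
The kernel is annihilated by $\partial_u^2+\partial_y^2+2\nu y^{-1}\partial_y$, which means that $\tau_{JJ}+\gamma^2\tau_{uu}=0$. Hence there is a function $m$, odd in $u$, with $m_u=\tau_J$ and $m_J=-\gamma^2\tau_u$. Note that $\tau_J=\widetilde P_y*\fn>0$, where $\widetilde P_y$ is the multiple of $y^{2\nu+1}r^{-2\nu-2}$ with unit integral. Thus
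\begin{equation}
2m(u,y)=\int_{-u}^u(\widetilde P_y*\fn)(u')\dd u'.
\label{m}
\end{equation}

\begin{lemma}
\label{l:tau}
For all $u\in\mathbb{R}$, $y>0$, and $i,j\ge0$,
\begin{gather*}
\tau\sim r^{-2\nu}+Jn(r),\qquad-y\tau_y\gtrsim Jn(r),\qquad|r^iy^j\partial_u^i\partial_y^j\tau|\lesssim\tau,\\
|y\tau_y+2\tau/\sigma|\lesssim r^{-2\nu}+\tau y/r.
\end{gather*}
\end{lemma}
\begin{proof}
Let $u\ge0$. The atom gives $\tau\gtrsim r^{-2\nu}$. The interval $u+y/2<v<u+y$ gives $\tau\gtrsim-y\tau_y\gtrsim Jn(r)$. If $u\le2y$, the upper bounds follow from $r\sim y$, from $\tau\lesssim y^{-2\nu}$, and by differentiating the kernel.

If $u>2y$, let $n_1$ be the product of $n$ with a cutoff at scale $u$ that is supported in $|v-u|\le u/2$ and equal to $1$ for $|v-u|\le u/4$. We hold the cutoff fixed when differentiating. The part $\fn-n_1\dd v$ contributes $O(r^{-2\nu-i-j})$ to $\partial_u^i\partial_y^j\tau$. In the contribution of $n_1$, move the $u$-derivatives onto $n_1$, where they give $O(r^{-i}n(r))$, and use that the kernel has integral $J$. This proves the upper bounds on the first line.

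Finally, $y\tau_y+2\tau/\sigma=J\,(y\partial_yP_y)*\fn$. The kernel $y\partial_yP_y$ has integral zero and first absolute moment $O(y)$, so $n_1$ contributes $O(Jn(r)y/r)$.
\end{proof}

For fixed $u$, $\tau$ decreases from $\infty$ to $0$ as $y$ increases. So each level set $\tau=t$ is a graph over the $u$-axis, along which $\mathrm{d}m/\mathrm{d}u=\tau_J+\gamma^2\tau_u^2/\tau_J>0$. On this graph $r^{-2\nu}\lesssim t\lesssim y^{-2\nu}$, so
\begin{equation}
y\lesssim t^{\alpha-1}\lesssim r,\qquad r\sim|u|+t^{\alpha-1}.
\label{r}
\end{equation}
By \eqref{m}, $m\to\pm m_*$ as $u\to\pm\infty$. Therefore $(u,y)\mapsto(t,m)=(\tau,m)$ is a diffeomorphism onto $(0,\infty)\times(-m_*,m_*)$. Inverting its Jacobian matrix gives \eqref{p-system}. We set $X_0:=\int_0^mJ\dd m$, so that $\partial_tX_0=u$ and $\ell=J\beta$.

\subsection{Estimates along particle paths}
Let $t$ be large. By \eqref{n} and \eqref{r}, $n(r)\approx r^{-1}(1+r)^{-D}$. For $r\le1$ it follows that $Jn(r)\gtrsim r^{1-2\nu}n(r)\approx r^{-2\nu}$, while for $r\ge1$ we have $r^{-2\nu}\le1$. Lemma~\ref{l:tau} therefore gives
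\begin{equation}
Jn(r)\approx t,\quad\text{and}\quad Jn(r)\sim t\ \text{ for }r\ge1.
\label{Jn}
\end{equation}
Put $p_1:=y\tau_u/\tau$ and $p_2:=y\tau_y/\tau$. The same lemma shows that $-p_2\approx1$ and that $|p_1|+|p_2+2/\sigma|\lesssim t^{\alpha-1}/r$. The coordinate vector fields are
\begin{equation}
\partial_s=\frac{p_1y\partial_u+p_2y\partial_y}{p_1^2+p_2^2},\qquad
\partial_z=\frac2\sigma\cdot\frac{\ell}{tr}\cdot\frac{(r\tau_u/\tau)y\partial_y-p_2r\partial_u}{p_1^2+p_2^2}.
\label{fields}
\end{equation}
In particular $\fe=-2\sigma^{-1}p_2/(p_1^2+p_2^2)$, so $\fe\approx1$ and $|\fe-1|\preceq t^{\alpha-1}/r$.

At fixed $t$ we have $\mathrm{d}x=t\fe^{-1}\dd u$, and hence $|X_0|\approx t|u|$. For $|u|\ge1$ we also get $\mathrm{d}m/\mathrm{d}u\sim n(u)$ from \eqref{Jn}, so that $m_*-|m|\sim|u|^{-D}$. Thus $\omega\sim1+|u|$ for all $u$, and \eqref{Jn} becomes $\ell\approx tr$. This proves all of the inequalities in (i) and (ii).

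To see that $\ell$ is a weight, consider the algebra of functions that are $\preceq1$ together with each of their iterated derivatives by $r\partial_u$ and $y\partial_y$. By Lemma~\ref{l:tau} it contains $y/r$ and $(p_1^2+p_2^2)^{-1}$, as well as the derivatives of $\ln\tau$, $\ln r$, and $\ln J$ by these two fields. Adjoin $\tanh z$ and $\ell/(tr)=J\beta/(\tau r)$. Every element of the enlarged algebra is $\preceq1$, and by \eqref{fields} it is closed under $\partial_s$ and $\partial_z$. So it consists of symbols, and it contains $\partial_s\ln\ell$ and $\partial_z\ln\ell$.

\subsection{Asymptotics as $t\to+\infty$}
Let $(\hat u,\hat y):=t^{1-\alpha}(u,y)$. Since $n$ is integrable, $\tau/t\to c_\sigma M(\hat u^2+\hat y^2)^{-\nu}$ together with first derivatives, uniformly on $\hat y\ge\delta$ for each $\delta>0$. By monotonicity in $y$, the graph $\tau=t$ converges uniformly to $\hat y^2=(u_\mathrm{c}^2-\hat u^2)_+$, where $u_\mathrm{c}^{2\nu}:=c_\sigma M$.

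For $|\hat u|<u_\mathrm{c}$ the formula for $\fe$ gives $\fe\to1/(\sigma\nu)=\alpha$. Hence $w=x/t^\alpha\to\hat u/\alpha$ locally uniformly there. As $w$ is increasing in $\hat u$ and $\rho^\sigma=\sigma y^2/4$, it follows that $t^\alpha\rho_0$ converges uniformly to \eqref{profile} with $w_\mathrm{c}=u_\mathrm{c}/\alpha$. By \eqref{m}, the mass of this limit on $|w|\le\hat u/\alpha$ is $M\int_{-\hat u}^{\hat u}\widetilde P_{\hat y}$. This tends to $M$ as $\hat u\uparrow u_\mathrm{c}$, so the limit is $R$.

Finally, locally uniformly for $u\ne0$, we have $t\rho_0=(P_y*\fn)(u)\to n(u)$ and $x/t=\int_0^u\fe^{-1}\dd u\to u$. The proof of Proposition~\ref{p:flow} is complete.

We record two consequences of (ii). Interpolating between $|\fe-1|\preceq t^\alpha/\ell$ and the symbol bounds for $\fe$, on squares of side $s^{-C}$, gives
\begin{equation}
|\partial_s^i\partial_z^j(\fe-1)|\preceq(t^\alpha/\ell)^{\frac12}.
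\label{e-small}
\end{equation}
Integrating $|\partial_s(\ell/t)|\preceq t^{\alpha-1}$ gives
\begin{equation}
\ell(s',z)/t'\le Cs^C\ell(s,z)/t,\quad s'=\ln t'\ge s.
\label{monotone}
\end{equation}

\section{Parametrix construction}
\label{s:parametrix}
In this section we perturb the particle paths to $X=X_0+Y$ in order to obtain a very accurate approximate solution of \eqref{nls}. Unknowns and forcing terms are real and odd in $z$.

\subsection{The equation for the paths}
Define $\rho(X,t):=\beta/X_z$ and $u(X,t):=X_t$, so that $\rho_t+(\rho u)_x=0$. The Madelung form of \eqref{nls} is $\mathcal P(Y)=0$, where
\[
\mathcal P(Y):=t^2(X_{tt}-\partial_x\Phi),\quad\Phi:=f(\rho)+\tfrac14\partial_x^2\ln\rho+\tfrac18(\partial_x\ln\rho)^2,\quad\partial_x=X_z^{-1}\partial_z.
\]
Introduce the weights
\begin{equation}
A:=\sigma t^2\rho_0^\sigma\ell^{-2}\preceq(t^\alpha/\ell)^2\preceq\omega^{-2},\qquad B:=\tfrac14t^2\ell^{-4}\preceq t^{2-4\alpha}\omega^{-4}.
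\label{AB}
\end{equation}
Taylor expansion in the quantities $\ell^{-1}\partial_z^jY$ gives
\begin{equation}
\begin{gathered}
\mathcal P(Y)=F_0+\cL Y+\cN(Y),\\
\cL:=\cL_0+B\partial_z^4,\qquad\cL_0Y:=Y_{ss}-Y_s+\beta^{-1}(\beta AY_z)_z.
\end{gathered}
\label{P}
\end{equation}
Since $X_0$ solves \eqref{euler}, $F_0$ is a combination of $t^2\rho_0^{\sigma+1}\ell^{-1}$ and $t^2\ell^{-3}$ with symbol coefficients. Thus
\begin{equation}
|\partial_z^jF_0|\preceq(1+t^{2-3\alpha})\omega^{-1}.
\label{F0}
\end{equation}
The remainder $\cN(Y)$ is a finite sum of terms of the forms
\begin{equation}
\begin{aligned}
&cA\rho_0\,\partial_z^jY\quad\text{and}\quad cA\ell^{-1}\Theta\,\partial_z^iY\partial_z^jY&&(d=2),\\
&cB\,\partial_z^jY&&(d=3),\\
&cB\ell^{-1}\Theta\,\partial_z^iY\partial_z^jY&&(d=4).
\end{aligned}
\label{N}
\end{equation}
Here $i,j\le d$, $c$ is a symbol, and $\Theta$ is a smooth function, near the origin, of $\rho_0$ and of $\ell^{-1}\partial_z^kY$ for $k\le d$.

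\subsection{Function spaces}
Fix $b$ and $\eps>0$, depending only on $\sigma$, such that
\begin{equation}
30\eps<\min\{b,\ b+3\alpha-2,\ 1-\alpha-b,\ \alpha-\tfrac12\}.
\label{parameters}
\end{equation}
This is possible because $\frac12<\alpha<1$, and it forces $b<\frac12$. We take $D_0:=8/(\sigma\eps)$. Next, $K$ is a sufficiently large integer depending on $\sigma$ and $D$. The time $T$ is chosen last. Put $K_2:=K$ and $N:=\frac12(1+\eps)K$, and define
\[
\vt_1:=t^b,\quad\lambda_1:=t^{\alpha-\frac12+4\eps},\qquad\vt_2:=t^b\left(\frac{\ell}{t\omega}\right)^K\preceq\vt_1,\quad\lambda_2:=\ell t^{-\frac12+\eps}.
\]
Let $K_1$ be an integer with $t^{N+7}\le\lambda_1^{K_1}\le t^{N+8}$. Then $K_1\ge K+14$.

For a weight $\vt$, let $H^k[\vt]$ be the Hilbert space with squared norm $\sum_{j\le k}\iint|\vt^{-1}\partial_z^jF|^2\dd z\dd s$. Forcing terms are measured in the sum space
\[
\cF:=\cF_1+\cF_2+\cF_3,\qquad\cF_i:=H^{K_i}[t^{-\eps}\vt_i]\ \ (i=1,2),\qquad\cF_3:=H^1[t^{-N}\omega^{-2}].
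\]
Elements of $\cF_1$ are very smooth. Those of $\cF_2$ are less smooth but are very small near the core $|x|\lesssim t^\alpha$. Those of $\cF_3$ are rough but decay rapidly in time, and they are left to Section~\ref{s:error}.

We seek $Y=Y_1+Y_2$ with $Y_i\in\cY_i$, where $\cY_i$ is the Hilbert space defined by the conditions $Y_i\in H^{K_i}[\vt_i]$ and $\partial_sY_i,\partial_s^2Y_i\in H^{K_i-4}[\vt_i]$. Sobolev's inequality in each variable gives
\begin{equation}
|\partial_z^jY_i|+|\partial_z^j\partial_sY_i|\preceq t^b\|Y_i\|_{\cY_i},\quad j\le K_i-5.
\label{pointwise}
\end{equation}

The following lemma is proved in Appendix~\ref{a:elementary}.
\begin{lemma}[Smoothing]
\label{l:smoothing}
Let $\lambda$ be a weight with $\lambda\ge t^c$ for some $c>0$. There is a parity-preserving operator $\Pi_\lambda$, acting at each fixed time and symmetric in $L^2(\lambda\dd z)$, such that for every weight $\vt$, every $k\le K_1$, and every $j\ge0$, the maps
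\[
\Pi_\lambda:H^k[\vt]\to H^{k+j}[s^C\vt\lambda^j],\qquad1-\Pi_\lambda:H^k[\vt]\to H^{k-j}[s^C\vt\lambda^{-j}]\quad(j\le k)
\]
are bounded for some $C$.
\end{lemma}

It allows us to trade smallness for derivatives.
\begin{lemma}[Small forcing terms]
\label{l:small}
\leavevmode
\begin{enumerate}
\item[(a)] Let $i\in\{1,2\}$ and $0\le d\le10$. Let $\varkappa$ be a weight with $\varkappa\preceq\omega^{-2}$ and $\varkappa\lambda_i^d\preceq t^{-2\eps}$. Then $H^{K_i-d}[\varkappa\vt_i]$ embeds in $\cF$ with norm $o(1)$.
\item[(b)] If $F$ is supported in $|X_0|\le t^{\alpha+2\eps}$, then $\|F\|_\cF\le o(1)\|F\|_{H^{K-4}[t\vt_2]}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The part $\Pi_{\lambda_i}F$ is small in $\cF_i$. The rest lies in $H^1[s^C\omega^{-2}\vt_i\lambda_i^{11-K_i}]$. It is small in $\cF_3$ because
\[
\vt_1\lambda_1^{11-K_1}\le t^{-N-1},\qquad\vt_2\lambda_2^{11-K}=t^{b-N-\eps K/2}\omega^{-K}\lambda_2^{11}\preceq t^{12-N-\eps K/2}.
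\]
(b) On the support we have $\omega\approx1$ and $t\vt_2\preceq t^{2-N-3\eps K/2}\lambda_1^K\omega^{-2}$. Hence $\Pi_{\lambda_1}F\in H^{K_1}[t^{13-3\eps K/2}]$ and $(1-\Pi_{\lambda_1})F\in H^1[t^{5-N-3\eps K/2}\omega^{-2}]$. These are small in $\cF_1$ and $\cF_3$, respectively.
\end{proof}

Since $\lambda_i\preceq\ell t^{-1/2+4\eps}$, we have $A\lambda_i^2\preceq t^{2\alpha-1+8\eps}$, $B\lambda_i^3\preceq t^{1/2-\alpha+12\eps}$, and $B\lambda_i^4\preceq t^{16\eps}$. By \eqref{parameters}, part (a) therefore applies for both values of $i$ to
\begin{equation}
(\varkappa,d)=(s^CAt^{b-\alpha},2),\quad(s^CBt^{10\eps},3),\quad(s^CBt^{b-\alpha},4).
\label{pairs}
\end{equation}
We will also use the cutoffs $\chi_j:=\chi(|X_0|t^{-\alpha-j\eps})$, which are symbols by Proposition~\ref{p:flow}(i).

\subsection{Smooth forcing}
For very smooth forcing, the elliptic operator $\cL_0$ dominates.
\begin{lemma}
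\label{l:elliptic}
For $F\in\cF_1$ of unit norm there is $Y$ with $\|Y\|_{\cY_1}\lesssim1$ and $\|\cL Y-F\|_\cF=o(1)$.
\end{lemma}
\begin{proof}
By density we may take $F$ smooth. We first solve $\cL_0Y=F$ on $\ln T<s<s_1$, with $Y=0$ at both ends. For $0<p<1$ and $V=t^{-p}Y$,
\begin{equation}
-\int t^{-2p}Y(Y_{ss}-Y_s)\dd s=\int\left(V_s^2+p(1-p)V^2\right)\dd s.
\label{hardy}
\end{equation}
Choose $b-\eps=p_{-1}<p_0<\dots<p_{K_1}<b$. By \eqref{hardy} and the Lax-Milgram lemma, there is an odd solution with
\begin{equation}
\iint t^{-2p_{-1}}(Y^2+Y_s^2+AY_z^2)\beta\dd z\dd s\lesssim1.
\label{LM}
\end{equation}
It is smooth up to the boundary by local elliptic regularity.

The derivatives $Y^{(j)}:=\partial_z^jY$ satisfy
\[
Y^{(j)}_{ss}-Y^{(j)}_s+(AY^{(j)}_z)_z=\partial_z^jF+A\sum_{i=1}^{j+1}c_{ij}Y^{(i)}
\]
with symbols $c_{ij}$. Multiply by $-t^{-2p_j}\zeta^2Y^{(j)}$, where $0\le\zeta(z)\le1$ is a cutoff. Using \eqref{hardy} and Cauchy-Schwarz, we obtain for $j\le K_1$
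\begin{multline*}
\iint t^{-2p_j}\zeta^2\left(|Y^{(j)}|^2+|Y_s^{(j)}|^2+A|Y^{(j+1)}|^2\right)\dd z\dd s\\
\lesssim1+\sum_{i=\min(1,j)}^j\iint t^{-2p_j}s^CA(\zeta^2+\zeta_z^2)|Y^{(i)}|^2\dd z\dd s.
\end{multline*}
For $j=0$ take $\zeta^2=\min(1,k\beta)$, so that $|\zeta_z|\lesssim\zeta$ and all integrals are finite. By \eqref{AB}, $s^CA\le\delta+C_\delta s^{C'}\beta$ for any $\delta>0$. The $\delta$-term is absorbed, and the other is controlled by \eqref{LM}. Let $k\to\infty$. For $j\ge1$ take compactly supported $\zeta\uparrow1$ with $|\zeta_z|\le1$. The right-hand side is then controlled by the preceding steps.

These bounds are uniform in $s_1$, and we take a weak limit as $s_1\to\infty$. Using the equation to estimate $Y_{ss}$, we obtain
\[
\|Y\|_{\cY_1}+\|A^{\frac12}\partial_z^{K_1+1}Y\|_{H^0[\vt_1]}\lesssim1.
\]

It remains to treat $\cL Y-F=B\partial_z^4Y$. On the support of $1-\chi_5$ we have $A^{-1/2}\preceq t^{10\eps}$. Thus $(1-\chi_5)B\partial_z^4Y$ is bounded in $H^{K_1-3}[s^CBt^{10\eps}\vt_1]$, and \eqref{pairs} applies. To $\chi_5B\partial_z^4Y$ we apply Lemma~\ref{l:small}(a) with $d=4$ and $\varkappa=s^Ct^2(\ell+t^{\alpha+5\eps})^{-4}$, for which $\varkappa\lambda_1^4\preceq t^{-4\eps}$.
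\end{proof}

\subsection{Forcing in the far field}
For forcing in $\cF_2$ the dispersive term is no longer a perturbation. Here we use that the flow is almost free away from the core.
\begin{lemma}
\label{l:far}
For $F\in\cF_2$ of unit norm there is $Y$ with $\|Y\|_{\cY_2}\lesssim1$ and $\|\cL Y-F\|_\cF=o(1)$.
\end{lemma}
\begin{proof}
We work on $\Omega:=\{t>T,\ X_0>t^{\alpha+\eps}\}$, whose sections at fixed $s$ are half-lines. By \eqref{AB} and \eqref{e-small}, the functions $A$, $B$, $\fe-1$ and each of their derivatives are $O(t^{-\eps/3})$ on $\Omega$. Moreover,
\begin{equation}
A_s/A=2-(2+\sigma)\fe=-\sigma+o(1),\qquad B_s/B=2-4\fe=-2+o(1).
\label{ABs}
\end{equation}
Set $\vt:=t^{-\eps/2}\vt_2$ and $p:=b-\eps/2\in(0,\frac12)$, so that $\partial_s\ln\vt=p+K(\fe-1)$. Let $\Lambda:=1-\partial_z$. Its inverse $\Lambda^{-1}V(z)=\int_z^\infty\ee^{z-z'}V(z')\dd z'$ commutes with $\partial_s$, and it maps $H^k$ to $H^{k+1}$ on each section with uniform bounds.

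Let $\cL':=\cL+cB\partial_z^3$, with the symbol $c:=(2-K)B_z/B-4\vt_z/\vt$. We conjugate $\cL'$ using the Leibniz formula $\Lambda^Ka=\sum_j\binom Kj(-1)^j(\partial_z^ja)\Lambda^{K-j}$. The result is
\begin{gather*}
\Lambda^K\vt^{-1}\cL'\vt\Lambda^{-K}=\mathcal M+E_0+\partial_sE_1+\partial_zA^{\frac12}E_2+\partial_z^2B^{\frac12}E_3=:\mathcal M',\\
\mathcal M:=(\partial_s+p)(\partial_s+p-1)+\partial_zA\partial_z+\partial_z^2B\partial_z^2.
\end{gather*}
Indeed, $c$ is chosen so that the coefficient of $\partial_z^3$ on the left is $2B_z$, as it is in $\mathcal M$. Each $E_i$ is a finite sum of operators $a\Lambda^{-j}$ with $j\ge0$ and $|a|\preceq t^{-\eps/6}$. So it has norm $o(1)$ on $L^2(\Omega)$.

Let $\mu:=(2+\sigma)/4$. For $\phi\in C_c^\infty(\Omega)$, integration by parts gives
\begin{multline*}
\iint(\phi_s-\mu\phi)\mathcal M^*\phi\dd z\dd s=\iint\Big[(1-2p+\mu)\phi_s^2+\mu p(1-p)\phi^2\\
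+(\mu A+\tfrac12A_s)\phi_z^2-(\mu B+\tfrac12B_s)\phi_{zz}^2\Big]\dd z\dd s.
\end{multline*}
Since $\sigma/2<\mu<1$, \eqref{ABs} shows that the integrand is $\gtrsim\phi_s^2+\phi^2+A\phi_z^2+B\phi_{zz}^2$. The terms involving the $E_i$ are absorbed, and we conclude that $\|\phi\|_{L^2}\lesssim\|(\mathcal M')^*\phi\|_{L^2}$. By the Hahn-Banach theorem there is $V$ with $\|V\|_{L^2(\Omega)}\lesssim1$ and $\mathcal M'V=\Lambda^K\vt^{-1}F$. The operator $\Lambda^K$ has no nonzero square-integrable null function on a right half-line. Hence $\widetilde Y:=\vt\Lambda^{-K}V$ solves $\cL'\widetilde Y=F$ on $\Omega$.

On $\Omega$, $\widetilde Y$ is bounded in $H^K[s^C\vt]$, and by the equation $\widetilde Y_{ss}-\widetilde Y_s$ is bounded in $H^{K-4}[s^C\vt]$. For large $C$, an interval $[s,s+s^{-C}]$ at fixed $z>0$ that starts in the support of $\chi_2$ stays in $\Omega$, and $\vt$ varies on it by a bounded factor. Interpolation on such intervals bounds $\widetilde Y_s$ and $\widetilde Y_{ss}$ in $H^{K-4}[s^C\vt]$ on that support.

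Let $Y$ be the odd extension of $\chi_2\widetilde Y$. Then $\|Y\|_{\cY_2}\lesssim1$, and for $z>0$,
\[
\cL Y-F=-(1-\chi_2)F+[\cL,\chi_2]\widetilde Y-\chi_2cB\partial_z^3\widetilde Y.
\]
The first two terms are $o(1)$ in $\cF$ by Lemma~\ref{l:small}(b), and the last is $o(1)$ by \eqref{pairs}.
\end{proof}

\subsection{Solution of the nonlinear problem}
Iterating Lemmas~\ref{l:elliptic} and \ref{l:far} and summing a geometric series, we find for each $F\in\cF$ a triple $(Y_1,Y_2,E)\in\cY_1\times\cY_2\times\cF_3$ of norm $\lesssim\|F\|_\cF$ with $\cL(Y_1+Y_2)=F+E$. The triple of least norm defines a bounded linear operator $\mathcal TF$. Put
\[
N_1:=\eps K/20,\qquad\cG:=H^{K-10}[(t\omega)^{-N_1}\vt_2].
\]

\begin{proposition}[Corrected paths]
\label{p:paths}
For each $g$ in the unit ball of $\cG$ there is a triple $(Y_1,Y_2,E)$ in the unit ball of $\cY_1\times\cY_2\times\cF_3$ such that $Y=Y_1+Y_2$ satisfies
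\begin{equation}
\mathcal P(Y)=t^2g/X_z+E.
\label{paths}
\end{equation}
The triple depends continuously on $g$ for the weak topologies.
\end{proposition}
\begin{proof}
We show that the map $(Y_1,Y_2,E)\mapsto\mathcal T(t^2g/X_z-F_0-\cN(Y))$ has size and Lipschitz constant $o(1)$ on the unit ball. By \eqref{F0} and \eqref{parameters}, $\|F_0\|_{\cF_1}=o(1)$. By \eqref{pointwise}, $X_z=\ell(1+o(1))$, and the first $K-6$ $z$-derivatives of $1/X_z$ are $\preceq1$. So Lemma~\ref{l:small}(a) applies to $t^2g/X_z$ with $i=2$, $d=10$, and $\varkappa=s^Ct^2(t\omega)^{-N_1}$.

Write $\cN(Y)=\cN_1+\cN_2$, where
\[
\cN_1:=\cN(Y_1),\qquad\cN_2:=\int_0^1\cN'(Y_1+\theta Y_2)Y_2\dd\theta.
\]
Take a term of $\cN_i$ that arises from a term of order $d$ in \eqref{N}, and differentiate it at most $K_i-d$ times. Every resulting monomial contains a derivative of $Y_i$, of order at most $K_i$. We estimate the highest such derivative in $H^0[\vt_i]$. Because $K\ge13$ and $K_1\ge K+5$, all other derivatives of $Y_1$ and $Y_2$ in the monomial are covered by \eqref{pointwise}. Since $\rho_0+t^b/\ell\preceq t^{b-\alpha}$, the term is bounded in $H^{K_i-d}[\varkappa\vt_i]$ with $(\varkappa,d)$ as in \eqref{pairs}. Hence it is $o(1)$ in $\cF$.

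Differences at two points of the ball give monomials of the same kind, with one factor replaced by a difference. They obey the same estimates, and so the map is a contraction.

Suppose that $g_k\rightharpoonup g$, and pass to a subsequence along which the fixed points converge weakly. Then $Y_k$ and its first four $z$-derivatives converge locally uniformly. The arguments of $\mathcal T$ therefore converge as distributions, and being bounded, they converge weakly in $\cF$. So the limit is the unique fixed point for $g$.
\end{proof}

\section{Error analysis}
\label{s:error}
In this section we turn the paths of Proposition~\ref{p:paths} into an exact solution and prove Theorem~\ref{t:main}. The letter $C_0$ denotes exponents that may increase from line to line but \emph{do not depend on $K$}. Norms such as $L^2\Sigma$ are taken over $(T,\infty)$ with respect to $\mathrm{d}t$. All estimates are uniform for $\|g\|_\cG\le1$.

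\subsection{The approximate solution}
Given $g$, let $X,\rho,u,\Phi$ be as in Section~\ref{s:parametrix}. Define $S$ by $S_x=u$, $S_t(0,t)=\Phi(0,t)$, and $S(0,T)=0$. Then $U:=\sqrt\rho\,\ee^{\ii S}$ satisfies
\begin{equation}
\ii U_t+\tfrac12U_{xx}+f(|U|^2)U=\cR U,\qquad\cR:=\Phi-S_t-\tfrac12u^2.
\label{U}
\end{equation}
We have $\cR=0$ at $x=0$, and $\cR_x=-t^{-2}\mathcal P(Y)$. So by \eqref{paths},
\[
\cR=-G-\mathcal E,\qquad G:=\int_0^zg\dd z,\qquad\mathcal E:=t^{-2}\int_0^zX_zE\dd z.
\]
Proposition~\ref{p:flow} and \eqref{pointwise} give
\begin{equation}
|\rho_x/\rho|\preceq t^{-\alpha},\quad|U_x/U|\lesssim\jx,\quad\jx\preceq t\omega,\quad\rho\lesssim\omega^{-D},\quad\|U\|_\Sigma\preceq t,
\label{U-bounds}
\end{equation}
where $\jx:=(1+x^2)^{1/2}$. From the definitions of $\cF_3$ and $\cG$ we then get
\begin{equation}
\|t^{N-1}\mathcal EU\|_{L^2\Sigma}=o(1),\qquad\|t^{N_1-2}\cR\|_{L^2W^{1,\infty}}=o(1).
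\label{residual}
\end{equation}

The linearization of \eqref{nls} at $U$ is
\[
\mathbf L\psi:=\ii\psi_t+\tfrac12\psi_{xx}+\mathbf V\psi,\qquad\mathbf V\psi:=(f(\rho)+\rho f'(\rho))\psi+f'(\rho)U^2\psi^*.
\]
It is symmetric for the real space-time inner product. By \eqref{U-bounds} and $\sigma D\ge4$, both coefficients of $\mathbf V$ and their $x$-derivatives are $O(t^5\jx^{-3})$. The following result is the heart of the argument.

\begin{proposition}[Solvability with polynomial loss]
\label{p:solve}
There is an exponent $C_*$, independent of $K$, with the following property. For each even $F$ with $t^{N-1}F\in L^2\Sigma$ there exist an even function $W$ and $\tilde g\in\cG$ such that
\begin{equation}
\mathbf LW=F+\widetilde GU,\qquad\widetilde G:=\int_0^z\tilde g\dd z,
\label{linear}
\end{equation}
and
\[
\sup_{t\ge T}t^{N-C_*}\|W\|_\Sigma+\|W_t\|_{L^2H^{-1}}+\|\tilde g\|_\cG\lesssim\|t^{N-1}F\|_{L^2\Sigma}.
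\]
\end{proposition}
The proof takes up the next three subsections.

\subsection{The multiplier identity}
Let $\psi\in C_c^\infty(\mathbb{R}\times(T,\infty))$ be even, and write $\psi=U\phi$ with $\phi=\phi_1+\ii\phi_2$. In this subsection and the next, time derivatives are taken at fixed $z$, and we integrate against the time-independent measure $\mathrm{d}m=\rho\dd x$. By \eqref{U},
\begin{equation}
\mathbf L\psi=UL\phi+\cR\psi,\qquad L\phi:=\ii\phi_t-Q\phi+\kappa\phi_1,
\label{L}
\end{equation}
where $Q\phi:=-(\rho\phi_x)_x/(2\rho)$ and $\kappa:=2\rho f'(\rho)>0$. Since $\fe\approx1$, \eqref{pointwise} gives
\begin{equation}
\tilde\fe:=-t\rho_t/\rho=\fe(1+o(1)),\qquad t\kappa_t/\kappa=-\sigma\fe(1+o(1)).
\label{rates}
\end{equation}
Set $H:=L\phi$ and
\[
N':=N-2,\qquad\mathrm{d}\varpi:=t^{-2N'-1}\dd m\dd t,\qquad[\phi]^2:=\iint t^{-1}(|\phi|^2+|\phi_x|^2)\dd\varpi.
\]
Using $\partial_x=\rho\partial_m$ and integrating by parts, we find
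\begin{equation}
-\iint t\Re(H\phi_t^*)\dd\varpi=\iint\left[\frac{N'+\tilde\fe}2|\phi_x|^2-\left(N'-\frac{t\kappa_t}{2\kappa}\right)\kappa\phi_1^2\right]\dd\varpi.
\label{id1}
\end{equation}
For a real function $\mu$ we similarly find (note that there is no complex conjugate on the left)
\begin{multline}
\iint\mu\Re(H\phi)\dd\varpi=\iint\Big[\frac\mu2(\phi_{2x}^2-\phi_{1x}^2)+\mu\kappa\phi_1^2\\
+\frac{\mu_x}2(\phi_2\phi_{2x}-\phi_1\phi_{1x})+\Big(\mu_t-\frac{2N'+1}t\mu\Big)\phi_1\phi_2\Big]\dd\varpi.
\label{id2}
\end{multline}
Add these identities with
\[
\mu:=N'+\tfrac14(2+\sigma)\fe.
\]
By \eqref{rates}, the coefficients of $\frac12\phi_{1x}^2$ and of $\kappa\phi_1^2$ both equal $\frac14(2-\sigma)\fe(1+o(1))$, and that of $\frac12\phi_{2x}^2$ is larger. All three are positive because the flow expands and $\sigma<2$.

In the remaining terms of \eqref{id2} we use $|\mu|+t|\mu_t|\preceq1$ and $|\mu_x|\le t^{-1/2}$. On the left of \eqref{id1} we substitute $\phi_t=-\ii(H+Q\phi-\kappa\phi_1)$. The term quadratic in $H$ vanishes, and the spatial integral is $O(\|H_x\|\|\phi_x\|+\|H\|\|\phi\|)$ with norms in $L^2(\mathrm{d}m)$. Cauchy-Schwarz now gives, for some $C_1\geq 0$,
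\begin{equation}
I_1\lesssim[t^2H]^2+I_0,\qquad I_1:=\iint\fe|\phi_x|^2\dd\varpi,\quad I_0:=\iint s^{C_1}t^{-1}|\phi|^2\dd\varpi.
\label{high}
\end{equation}

\subsection{Low frequencies}
We split $\phi$ into three parts in order to estimate $I_0$. Let $\chi_*:=\chi(\omega t^{-\eps/4})$. This function is nonincreasing in $t$, and $|\partial_x\chi_*|\preceq t^{-\alpha}$. On its support $\kappa\lesssim t^{-2}$, because $D\ge D_0$. The equation $L\phi=H$ gives
\[
\frac{\mathrm d}{\mathrm dt}\|\chi_*\phi\|^2\le2\|\chi_*\phi\|\left(\|\phi_x\partial_x\chi_*\|+\|\kappa\chi_*\phi\|+\|H\|\right).
\]
Multiply by $s^{C_1}t^{-2N'-1}$ and integrate in time. Since $\alpha>\frac12$, the contribution of $\chi_*\phi$ to $I_0$ is $\lesssim o(1)I_1+[t^2H]^2$.

Next put $\phi_0:=(1-\chi_*)\phi$, $\lambda:=\ell t^{-1/2+\eps/8}$, and $\Pi:=\Pi_\lambda$. By Lemma~\ref{l:smoothing} with $k=j=1$, the contribution of $(1-\Pi)\phi_0$ to $I_0$ is $o(1)(I_1+I_0)$. Together with \eqref{high}, this yields
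\begin{equation}
[\phi]\lesssim[t^2H]+\|\Pi\phi_0\|_{L^2(\mathrm d\varpi)}.
\label{modlow}
\end{equation}

Write $\langle\cdot,\cdot\rangle$ for the real inner product of $L^2(\mathrm{d}m\dd t)$. The last term in \eqref{modlow} equals $\langle\Pi\phi_0,\Gamma\rangle$ for some even $\Gamma$ in the unit ball of $H^0[t^{1-N}\beta^{-1/2}]$. Hence it equals $\langle\phi,h\rangle$, where
\[
h:=(1-\chi_*)\lambda\beta^{-1}\Pi(\beta\lambda^{-1}\Gamma).
\]
For each $j$, $h$ is bounded in $H^j[s^Ct^{1-N}\beta^{-1/2}\lambda^j]$. On its support $\omega\le t^{\eps/4}$, so $\beta^{-1/2}\lesssim t^{C_0}$ and
\[
t^{-N}\lambda^K\le t^{-\eps K/8}\left(\frac\ell{t\omega}\right)^K.
\]
Taking $j=K$ and $j=4$, we see that for large $K$, $h$ is bounded in
\begin{equation}
H^K[(t\omega)^{-N_1-3}\vt_2]\cap H^4[t^{C_0-N}\omega^{-1}].
\label{h}
\end{equation}

We now replace $h$ by a real function that vanishes at $z=0$. Let $k:=\int_t^\infty\Im h\dd t'$, integrated at fixed $z$. By Cauchy-Schwarz and \eqref{monotone}, $k$ is bounded in \eqref{h} with $N_1+1$ in place of $N_1+3$ and a larger $C_0$. The function
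\[
h_1:=h+Lk=\Re h+(\kappa-Q)k
\]
is real and even. By \eqref{pointwise}, the coefficients of $\kappa-Q$ in the variable $z$ are $\preceq1$ together with their first $K-7$ derivatives. So $\tilde g:=\partial_zh_1$ is bounded in
\[
\cG':=\cG\cap H^1[t^{C_0-N}\omega^{-1}].
\]
With $k_0(t):=-\int_t^\infty h_1|_{z=0}\dd t'$ we have $h=\widetilde G-L(k+\ii k_0)$. Moreover, $t^{N-C_0}(k+\ii k_0)$ is bounded in $L^2(\mathrm{d}m\dd t)$. Since $L$ is symmetric, \eqref{modlow} becomes
\begin{equation}
[\phi]\lesssim[t^{C_0}L\phi]+\sup_{\|\tilde g\|_{\cG'}\le1}|\langle\phi,\widetilde G\rangle|.
\label{apriori-L}
\end{equation}

\subsection{Duality and regularity}
By \eqref{L} and \eqref{U-bounds}, the first term on the right of \eqref{apriori-L} is $\lesssim\|t^{C_0-N}(\mathbf L\psi-\cR\psi)\|_{L^2\Sigma}$. The free group $\ee^{\ii t\partial_x^2/2}$ has norm $O(1+|t|)$ on $\Sigma$ and on its dual $\Sigma'$. Duhamel's formula from time $T$ and the bounds on $\mathbf V$ therefore give
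\[
\|\psi(t)\|_\Sigma\lesssim t^{N+C_0}\left(\|t^{-N}\mathbf L\psi\|_{L^2\Sigma}+[\phi]\right).
\]
We take $K$ so large that $N_1-2$ exceeds the sum of these two exponents $C_0$. Then \eqref{residual} lets us absorb the term $\cR\psi$, and we obtain
\begin{equation}
\|t^{1-N}\psi\|_{L^2L^2}\lesssim\|t^{C_0-N}\mathbf L\psi\|_{L^2\Sigma}+\sup_{\|\tilde g\|_{\cG'}\le1}\left|\Re\iint\psi^*\widetilde GU\dd x\dd t\right|.
\label{apriori}
\end{equation}

Normalize $\|t^{N-1}F\|_{L^2\Sigma}=1$. By \eqref{apriori} and the Hahn-Banach theorem, \eqref{linear} has a distributional solution with $W$ even and
\[
\|t^{N-C_0}W\|_{L^2\Sigma'}+\|\tilde g\|_{\cG'}\lesssim1.
\]
The definition of $\cG'$ also gives $\|t^{N-C_0}\widetilde GU\|_{L^2\Sigma}\lesssim1$. The function $\ee^{-\ii t\partial_x^2/2}W$ lies in $L^2\Sigma'$ and its derivative lies in $L^1\Sigma'$. So it tends to zero, and
\begin{equation}
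W(t)=\ii\int_t^\infty\ee^{\ii(t-t')\partial_x^2/2}\left(F+\widetilde GU-\mathbf VW\right)(t')\dd t'.
\label{duhamel}
\end{equation}
The first two terms contribute $O(t^{C_0-N})$ in $\Sigma$.

For the third term we use the dual form of the local smoothing estimate of \cite{KPV},
\[
\Big\||\partial_x|^{\frac12}\int\ee^{-\ii t\partial_x^2/2}Z(t)\dd t\Big\|_{L^2}\lesssim\|Z\|_{L^1_xL^2_t}\lesssim\|\jx Z\|_{L^2L^2}.
\]
Combined with Minkowski's inequality for low frequencies, it bounds the $H^{j+1/2}$ norm of $\int_t^\infty\ee^{-\ii t'\partial_x^2/2}Z\dd t'$ by $\|t'\jx Z\|_{L^2((t,\infty);H^j)}$. The operator $\jx\mathbf V$ has norm $O(t^5)$ from $\Sigma'$ to $H^{-1}$, and on $H^j$ for $|j|\le1$. Applying this successively with $j=-1,-\frac12,0,\frac12$ gives $\|W\|_{H^1}\lesssim t^{C_0-N}$.

Then $\|\mathbf VW\|_\Sigma\lesssim t^{C_0-N}$, and \eqref{duhamel} gives $\|W\|_\Sigma\lesssim t^{C_0-N}$. The bound for $W_t$ follows from \eqref{linear}. This proves Proposition~\ref{p:solve}.

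\subsection{The exact solution}
Put $\mathsf f(q):=f(|q|^2)q$ and $\mathcal Q(W):=\mathsf f(U+W)-\mathsf f(U)-\mathbf VW$. We check in Appendix~\ref{a:elementary} that
\begin{equation}
\|\mathcal Q(W)\|_\Sigma\lesssim\|W\|_\Sigma^{1+\theta}\quad\text{for }\|W\|_\Sigma\le1,\qquad\theta:=\min(1,2\sigma).
\label{Q}
\end{equation}
Our last requirement on $K$ is that $(1+\theta)(N-C_*)>N$. Let $\mathcal K$ be the set of pairs $(g,W)$, with $W$ even, such that
\[
\|g\|_\cG\le1,\qquad\|W(t)\|_\Sigma\le t^{C_*-N}\ \text{for a.e. }t,\qquad\|W_t\|_{L^2H^{-1}}\le1.
\]
This set is convex, compact, and metrizable in the weak topology of $\cG\times L^2\Sigma$. For $(g,W)\in\mathcal K$, form $U$, $\mathcal E$, $\mathbf L$, and $\mathcal Q$ from $g$. Let $\mathcal A(g,W)$ be the set of all $(\tilde g,\widetilde W)\in\mathcal K$ such that
\begin{equation}
\mathbf L\widetilde W=\mathcal EU-\mathcal Q(W)+\widetilde GU.
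\label{fixed}
\end{equation}
The set $\mathcal A(g,W)$ is convex. By \eqref{residual} and \eqref{Q}, $\|t^{N-1}(\mathcal EU-\mathcal Q(W))\|_{L^2\Sigma}=o(1)$. So it is nonempty for large $T$, by Proposition~\ref{p:solve}.

The graph of $\mathcal A$ is closed. To see this, take a weakly convergent sequence in the graph. The functions $W$ and $\widetilde W$ converge locally uniformly, by the bounds defining $\mathcal K$ and the Arzel\`a-Ascoli theorem. By Proposition~\ref{p:paths}, $X$, $X_t$, and their first four $z$-derivatives also converge locally uniformly, and hence so does $U$. Finally, $\mathcal E$ and $\widetilde G$ converge weakly in $L^2_{\mathrm{loc}}$ as functions of $(t,z)$. We can therefore pass to the limit in the weak form of \eqref{fixed}, using the variables $(t,z)$ in the terms with $\mathcal E$ and $\widetilde G$.

The Kakutani-Fan-Glicksberg theorem \cite{Glicksberg} states that a set-valued self-map of a nonempty compact convex subset of a Hausdorff locally convex space has a fixed point if it has closed graph and nonempty convex values. So there is a pair $(g,W)\in\mathcal A(g,W)$. For this pair $\widetilde G=G$, and $q:=U+W$ satisfies
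\[
\ii q_t+\tfrac12q_{xx}+\mathsf f(q)=-(G+\mathcal E)U+\mathbf LW+\mathcal Q(W)=0.
\]
Since $q$ and $\mathsf f(q)$ are locally bounded in time with values in $\Sigma$, Duhamel's formula shows that $q\in C([T,\infty);\Sigma)$.

\subsection{Asymptotics as $t\to+\infty$}
We have $\|W\|_\Sigma\le t^{-1}$ and $\|U\|_{L^2}^2=2m_*$. Conservation of mass then gives $\|q\|_{L^2}^2=M+\int n\dd v$. By \eqref{pointwise}, at equal values of $z$ and uniformly in $z$,
\[
X=X_0(1+o(1)),\qquad\rho=\rho_0(1+o(1)),\qquad u=u_0+o(t^{\alpha-1}),\qquad t\to\infty.
\]
Also $U_x=(\ii u+\rho_x/(2\rho))U$, where $|\rho_x/\rho|\preceq t^{-\alpha}$ and $-\alpha<\alpha-1$. Thus \eqref{main-core} and \eqref{main-rest} follow from Proposition~\ref{p:flow}(iii). The proof of Theorem~\ref{t:main} is complete.

\appendix
\section{Elementary estimates}
\label{a:elementary}
\begin{proof}[Proof of Lemma~\ref{l:smoothing}]
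At fixed $s$, let $\xi:=\int_0^z\lambda\dd z$. Let $\Pi_\lambda$ be convolution in $\xi$ with a real even function in $C_c^\infty(-1,1)$ that has integral one and vanishing moments of orders $1,\dots,K_1$. We have $\partial_z^j=\sum_{i\le j}c_{ij}\lambda^i\partial_\xi^i$ with symbols $c_{ij}$ and $c_{jj}=1$. Up to powers of $s$, the fixed-time norm in $H^k[\vt]$ is therefore equivalent to
\[
\sum_{i\le k}\|\vt^{-1}\lambda^{i-\frac12}\partial_\xi^iF\|_{L^2(\mathrm d\xi)}.
\]
Every weight varies by a bounded factor on unit intervals in $\xi$, because $|\partial_\xi\ln\vt|\preceq1/\lambda$. In any such weighted $L^2$ norm, it follows that $\|\partial_\xi^i\Pi_\lambda F\|\lesssim\|\partial_\xi^{\min(i,k)}F\|$. Taylor's formula gives $\|\partial_\xi^i(1-\Pi_\lambda)F\|\lesssim\|\partial_\xi^{i+j}F\|$ for $j\le K_1$. These are the two claims.
\end{proof}

\begin{proof}[Proof of \eqref{Q}]
Regard $\mathsf f$ as a map of $\mathbb{R}^2$. On bounded sets $\mathsf f'$ is $\theta$-H\"older continuous, and $|\mathsf f^{(j)}(q)|\lesssim|q|^{1+\theta-j}$ for $q\neq0$ and $j=2,3$. Hence $|\mathcal Q(W)|\lesssim|W|^{1+\theta}$. Also,
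\[
\partial_x\mathcal Q(W)=[\mathsf f'(U+W)-\mathsf f'(U)]W_x+[\mathsf f'(U+W)-\mathsf f'(U)-\mathsf f''(U)W]U_x.
\]
The first bracket is $O(|W|^\theta)$. The second is $O(|W|^{1+\theta}/|U|)$. This follows from Taylor's formula if $|W|\le|U|/2$, and by estimating its terms separately otherwise. Now \eqref{Q} follows from $|U_x/U|\lesssim\jx$ and $\|W\|_{L^\infty}\lesssim\|W\|_\Sigma$.
\end{proof}

\end{document}
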